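# Heavy molecules in self-generated magnetic field up to the collapse threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study heavy atoms and molecules with Pauli kinetic energy and a self-generated magnetic field, without assuming that the coupling is small. We establish the Scott correction, with a power-saving remainder, for all couplings below the collapse threshold $\kappa_c$, and show that this range is optimal. We prove that the Scott coefficient $S(\kappa)$ tends to $-\infty$ as $\kappa\uparrow\kappa_c$. In particular it is not constant, which answers a question of Erdős–Fournais–Solovej and of Ivrii. Before it collapses, a heavy atom passes through a phase in which its core carries a spontaneous magnetic field of energy $\asymp Z^2$.

## 0. Introduction

Consider the Pauli operator
$$H_{A,V}=\mathcal D_A^2-V,\qquad \mathcal D_A=(D-A)\cdot\boldsymbol\sigma,\qquad D=-i\nabla,$$
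in $L^2(\mathbb R^3,\mathbb C^2)$. On antisymmetric functions of $N$ variables consider
$$\mathsf H_A=\sum_{j}(H_{A,V})_{x_j}+\sum_{j<k}|x_j-x_k|^{-1},\qquad V=\sum_{1\le m\le M}\frac{Z_m}{|x-y_m|}.$$
The ground state energy with a self-generated field is
$$E_N^*=\inf_A E_N(A),\qquad E_N(A)=\inf\operatorname{Spec}\mathsf H_A+\alpha^{-1}\int|\nabla\times A|^2\,dx.\tag{0.1}$$
Here $\alpha$ is $8\pi$ times the square of the fine structure constant. We let $Z=\sum Z_m\to\infty$ with $M$ fixed.

Earlier asymptotic results require the couplings $\alpha Z_m$ to lie below an unspecified small constant. Under this assumption L. Erdős and J. P. Solovej [ES] identified the leading term as the Thomas–Fermi energy $\mathcal E_N^{\rm TF}$. L. Erdős, S. Fournais and J. P. Solovej [EFS3] obtained the Scott term $\sum 2Z_m^2S(\alpha Z_m)$, where $S(+0)=\frac18$, with remainder $o(Z^2)$. V. Ivrii [I1] improved the remainder at fixed small coupling to $O(Z^{16/9})$ for atoms, and to $O(Z^2/\log Z)$ for nuclei at distances $\asymp Z^{-1/3}$. When the coupling tends to zero fast enough he also obtained the Dirac and Schwinger terms.

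Two questions were left open: how far the asymptotics extends, and whether the field affects it at all. In particular, it was not excluded that $S$ equals $\frac18$ up to a critical coupling and $-\infty$ beyond it. See [EFS3, Remark 1.4], [I1, Remark 2.5.2 and Problem 2.6.4] and the review [FMS, §3.3.2]. We answer both questions.

In Section 1 we study the number
$$\kappa_c=\inf_A\frac{\int|\nabla\times A|^2dx}{\int|x|^{-1}\rho_A\,dx},\tag{0.2}$$
where $\rho_A$ is the density of the orthogonal projector onto $\ker\mathcal D_A$. It is the many-fermion analogue of the one-electron threshold of J. Fröhlich, E. H. Lieb and M. Loss [FLL]; see also [LL]. We show that non-interacting electrons near a nucleus are stable for $\kappa<\kappa_c$. The key result of the paper is that they are *unstable at $\kappa=\kappa_c$ itself* (Theorem 1.6).

In Section 2 we complement the known local semiclassical estimate from below by an estimate from above which is quadratic in the field. The corresponding error in [EFS2, Theorem 3.2] is linear in the field, and this is not enough for our purpose.

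In Section 3 we construct $S(\kappa)$ for all $\kappa<\kappa_c$ and prove that
$$S(\kappa)\to-\infty\qquad\text{as }\kappa\uparrow\kappa_c .\tag{0.3}$$
It follows that there is $\kappa_s\in[0,\kappa_c)$ such that $S$ decreases continuously and strictly from $\frac18$ to $-\infty$ on $(\kappa_s,\kappa_c)$ (Theorem 3.3).

In Section 4 we return to (0.1), with $N\asymp Z_m\asymp Z$ and internuclear distances $\gtrsim Z^{-1/3}$. We prove that, with a universal $\delta>0$,
$$E_N^*=\mathcal E_N^{\rm TF}+\sum_m2Z_m^2S(\alpha Z_m)+O(Z^{2-\delta})\qquad\text{if }\ \max_m\alpha Z_m\le\bar\kappa<\kappa_c\tag{0.4}$$
(Theorem 4.1). Such a remainder was conjectured for small couplings in [EFS3, Remark 1.3]. No finite Scott term exists at or above $\kappa_c$ (Theorem 4.2). Finally, we describe the almost minimizing fields. If $\alpha Z_m$ tends to a point of $(\kappa_s,\kappa_c)$, they carry energy $\asymp Z^2$ at distance $\asymp Z^{-1}$ from $y_m$ (Theorem 4.3).

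We do not reach the Dirac and Schwinger terms, and for weakly coupled atoms the remainder of [I1] is better than ours. We do not study the behaviour of $S$ at small $\kappa$.

## 1. Zero modes and the critical coupling

### 1.1. Preliminary analysis

We write $\|\cdot\|$ for the $L^2$-norm, $B_r=B(0,r)$, and $\dot H^1=\{A\in L^6:\partial A\in L^2\}$, where $\partial A=(\partial_iA_j)$. We have $\|\partial A\|^2=\|\nabla\times A\|^2+\|\nabla\cdot A\|^2$, and removing the gradient part of $A$ is a gauge transformation. Hence all infima may be taken over $\dot H^1$ with field energy $\|\partial A\|^2$, and minimizers are then divergence free. Adding a constant vector to $A$ is also a gauge transformation.

A *state* is an operator $0\le\gamma\le1$ with $\operatorname{Tr}(1+D^2)\gamma<\infty$. Its density is $\rho_\gamma$, and it is *supported in* $X$ if $\rho_\gamma=0$ outside $X$. We put
$$K_A(\gamma)=\operatorname{Tr}\mathcal D_A^2\gamma,\qquad \operatorname{Tr}^-(\phi H\phi)=\inf_\gamma\operatorname{Tr}(H\phi\gamma\phi).$$
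Traces are understood in the sense of forms. The infimum over states is the sum of the negative eigenvalues of $\phi H\phi$.

*Dilation by $\lambda$* replaces $A$ by $A^\lambda(x)=\lambda A(\lambda x)$ and spinors $f$ by $\lambda^{3/2}f(\lambda x)$. It multiplies $K_A(\gamma)$ by $\lambda^2$, and both $\int|x|^{-1}\rho_\gamma$ and $\|\partial A\|^2$ by $\lambda$.

The magnetic Lieb–Thirring inequality of E. H. Lieb, M. Loss and J. P. Solovej [LLS] states that for $U\ge0$
$$\int U\rho_\gamma\le K_A(\gamma)+C\int U^{5/2}+C\|\partial A\|^{3/2}\|U\|_{L^4}.\tag{1.1}$$
The last term is at most $t\|\partial A\|^2+Ct^{-3}\int U^4$ for any $t>0$. As in [ES], take $U=\epsilon\min(\rho_\gamma^{2/3},t\rho_\gamma^{1/3})$ with a small constant $\epsilon$. This gives
$$\int\min(\rho_\gamma^{5/3},t\rho_\gamma^{4/3})\le CK_A(\gamma)+Ct\|\partial A\|^2.$$
Since $\rho^{4/3}\le t^{-1}\min(\rho^{5/3},t\rho^{4/3})+t\rho$, optimization in $t$ yields
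$$\int\rho_\gamma^{4/3}\le C\|\partial A\|^2+C\bigl(K_A(\gamma)\operatorname{Tr}\gamma\bigr)^{1/2}.\tag{1.2}$$
Also $\|Af\|\le C\|A\|_{L^6}\|f\|^{1/2}\|Df\|^{1/2}$. Therefore, for $\gamma$ supported in $X$,
$$\operatorname{Tr}D^2\gamma\le CK_A(\gamma)+C\|A\|_{L^6(X)}^4\operatorname{Tr}\gamma .\tag{1.3}$$

The operator $\mathcal D_A$ is self-adjoint on $H^1$. Let $P_A$ be the projector onto its kernel, which may have infinite dimension. Let $\rho_A$ be the density of $P_A$, and put
$$\Phi(A)=\int|x|^{-1}\rho_A\,dx.$$
Applying (1.2) to subprojectors of finite rank, we get $\int\rho_A^{4/3}\le C\|\partial A\|^2$. If $\chi\in C_0^\infty$ and $0\le\chi\le1$, then $K_A(\chi P_A\chi)=\int|\nabla\chi|^2\rho_A$, so $\chi P_A\chi$ is a state by (1.3).

For $\|\partial A\|=1$ we conclude that $\Phi(A)\le C$, using Hardy's inequality near the origin and Hölder's inequality elsewhere. By dilation, $\kappa_c>0$. The zero mode of M. Loss and H.-T. Yau [LY] gives $\kappa_c\le9\pi^3$. By definition
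$$\Phi(A)\le\kappa_c^{-1}\|\partial A\|^2.\tag{1.4}$$

**Lemma 1.1.** *Let $\Omega$ be $\mathbb R^3$ or $\mathbb R^3\setminus\{0\}$. Let $A_n,A\in\dot H^1$, where $A_n$ is bounded in $L^6_{\rm loc}(\Omega)$ and $A_n\to A$ in $L^2_{\rm loc}(\Omega)$. Let $\gamma_n$ be either $P_{A_n}$ or states with $K_{A_n}(\gamma_n)\to0$. Assume that their densities $\rho_n$ are bounded in $L^1_{\rm loc}(\Omega)$. Then for $\chi\in C_0^\infty(\Omega)$*
$$\limsup_n\int\chi^2|x|^{-1}\rho_n\le\int\chi^2|x|^{-1}\rho_A .$$
*If $\Omega=\mathbb R^3$ and $\rho_n$ is bounded in $L^{4/3}$, this also holds with $\chi=1$.*

*Proof.* Passing to a subsequence, assume that $\gamma_n\to\gamma$ in the weak operator topology, so $0\le\gamma\le1$. For $f\in C_0^\infty(\Omega)$ we have $\mathcal D_{A_n}f\to\mathcal D_Af$ in $L^2$ and
$$\|\gamma_n\mathcal D_{A_n}f\|^2\le K_{A_n}(\gamma_n)\|f\|^2\to0.$$
Thus $\gamma\mathcal D_Af=0$. For both choices of $\Omega$ such $f$ are dense in $H^1$. So $\gamma$ vanishes on the range of $\mathcal D_A$, and $\gamma\le P_A$.

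By (1.3) the operators $\langle D\rangle\chi\gamma_n\chi\langle D\rangle$ are bounded in the trace class. Hence they converge weak-$*$ to $\langle D\rangle\chi\gamma\chi\langle D\rangle$. Testing with the compact operator $\langle D\rangle^{-1}|x|^{-1}\langle D\rangle^{-1}$ proves the first claim. The second follows from $\int_{|x|>R}|x|^{-1}\rho_n\le CR^{-1/4}$. ∎

### 1.2. Subcritical couplings

**Proposition 1.2.** *(i) Let $\kappa<\kappa_c$ and $r>0$. For all $A$ and all states supported in $B_r$,*
$$K_A(\gamma)-\int|x|^{-1}\rho_\gamma+\kappa^{-1}\|\partial A\|^2\ge-C(\kappa,r).$$

*(ii) Equality holds in (1.4) for some $A\ne0$.*

*Proof.* (i) We use a blow-up argument, as [FLL] does for one electron. If the claim fails, there are pairs $(A_n,\gamma_n)$ with negative left-hand side and $\lambda_n=\int|x|^{-1}\rho_n\to\infty$. Note that $\operatorname{Tr}\gamma_n\le r\lambda_n$. After dilation by $\lambda_n^{-1}$,
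$$\int|x|^{-1}\rho_n=1,\qquad K_{A_n}(\gamma_n)\le\lambda_n^{-1},\qquad\|\partial A_n\|^2\le\kappa .$$
By (1.2), $\rho_n$ is bounded in $L^{4/3}$. For a weak limit point $A$ of $A_n$, Lemma 1.1 gives $1\le\Phi(A)\le\kappa/\kappa_c$, a contradiction.

(ii) Take $\|\partial A_n\|=1$ with $\Phi(A_n)\to\kappa_c^{-1}$. A weak limit point $A$ has $\|\partial A\|\le1$, and $\Phi(A)\ge\kappa_c^{-1}$ by Lemma 1.1. ∎

The next crude bound is a variant of [ES, Lemma 2.1].

**Corollary 1.3.** *Let $R\ge1$. Let $\gamma$ be supported in $B_{2R}$ and satisfy $K_A(\gamma)\le z\int|x|^{-1}\rho_\gamma$. Then*
$$K_A(\gamma)+\int|x|^{-1}\rho_\gamma+R^{-1}\operatorname{Tr}\gamma\le C(z)\bigl(R^{1/2}+\|\partial A\|^2\bigr).$$
*In particular, by (1.3), $\operatorname{Tr}(1+D^2)\gamma\le CR^{3/2}$ when $\|\partial A\|$ is bounded.*

*Proof.* It suffices to bound $K_A(\gamma)-2z\int|x|^{-1}\rho_\gamma$ from below by $-C(R^{1/2}+\|\partial A\|^2)$. Localize to $B_1$ and to $\{|x|>\frac12\}$ by the IMS formula. The localization error only replaces $2z$ by a larger constant $z'$. In $B_1$, dilate by $1/z'$ and use Proposition 1.2(i). In the outer region use (1.1) with $U=z'|x|^{-1}\mathbf 1(\frac12<|x|<2R)$. ∎

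We will cut off fields by the following version of [EFS2, Lemmas 2.1 and 2.2].

**Lemma 1.4.** *Let $A\in H^1_{\rm loc}$, $r>0$ and $\Lambda\ge2$. There is $A'\in\dot H^1$, vanishing outside $B_{\Lambda r}$, such that $A'-A$ is constant in $B_r$ and*
$$\|\partial A'\|^2\le\int_{B_{\Lambda r}}|\partial A|^2+C_0\Lambda^{-3}\int_{r<|x|<\Lambda r}|\partial A|^2 .$$

*Proof.* Take $r=1$ and subtract from $A$ its mean over the unit sphere. In the annulus $1<|x|<\Lambda$ let $A'$ be harmonic, equal to $A$ on the inner sphere and to $0$ on the outer one.

Consider a normalized spherical harmonic of degree $l\ge1$ on the inner sphere, and put $q=\Lambda^{-2l-1}$. Our extension has Dirichlet integral $(l+1+lq)/(1-q)$. The smallest Dirichlet integral among all extensions is attained with the Neumann condition on the outer sphere, and equals $(l+1)(1-q)/(1+(1+l^{-1})q)$. The ratio is at most $1+C_0\Lambda^{-3}$. ∎

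### 1.3. The critical coupling

Let $e(s)=\int_{|x|>s}|\partial A|^2$. We first count zero modes in a shell.

**Lemma 1.5.** $\displaystyle\int_{s<|x|<2s}\rho_A\le C+C\bigl(s\,e(s/2)\bigr)^{3/4}$.

*Proof.* By dilation take $s=1$. Let $\Omega_k$ be the $\frac14(1-2^{-k})$-neighbourhood of the shell, with $\Omega_0$ the shell itself, and let $\Omega=\bigcup\Omega_k$. The numbers $N_k=\int_{\Omega_k}\rho_A$ form a bounded sequence.

By the Poincaré inequality, $A$ agrees in $\Omega$, up to a constant, with a field $A'\in\dot H^1$ such that $\|\partial A'\|^2\le Ce(\frac12)$. So for states supported in $\Omega$ we may replace $\|\partial A\|^2$ by $Ce(\frac12)$ in (1.1).

Take a cut-off $\chi_k$ supported in $\Omega_{k+1}$, equal to $1$ in $\Omega_k$, with $|\nabla\chi_k|\le C2^k$. With $\gamma=\chi_kP_A\chi_k$ and $U=t\mathbf 1_\Omega$ we obtain
$$tN_k\le C_14^kN_{k+1}+Ct^{5/2}+Ct\,e(\tfrac12)^{3/4}.$$
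For $t=16C_14^k$ this becomes $N_k\le\frac1{16}N_{k+1}+C8^k+Ce(\frac12)^{3/4}$. Iteration gives the bound on $N_0$. ∎

Now define
$$F(r)=\inf\Bigl(K_A(\gamma)-\int|x|^{-1}\rho_\gamma+\kappa_c^{-1}\|\partial A\|^2\Bigr)\le0,$$
where both $A$ and $\gamma$ are supported in $B_r$.

**Theorem 1.6.** *$F(r)=-\infty$ for every $r>0$.*

The idea is as follows. If an optimizer of (1.4) is dilated by a large $\lambda$, the terms of order $\lambda$ cancel. Changing the field by a relative amount $\lambda^{-1}$ then gains an energy of order one. Such gains, made on widely separated scales, add up. The difficulty is that we know nothing in advance about the decay of the optimizer.

*Proof.* Suppose that $F(r_0)>-\infty$ for some $r_0$.

(i) *We claim that $F(r)\to0$ as $r\to0$.* Take a pair $(A,\gamma)$ supported in $B_{r_0}$ with energy below $F(r_0)+\epsilon$. Let $\eta$ be a smooth cut-off, equal to $0$ in $B_1$ and to $1$ outside $B_2$. By Hardy's inequality, multiplication by $\eta(x/r)$ is uniformly bounded in $H^1$ and tends strongly to the identity as $r\to0$. Hence for small $r$ we may assume that $A$ and $\rho_\gamma$ vanish in $B_r$.

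We can then add any pair supported in $B_r$. The sum of the two states is a state, and the energies add. Thus $F(r_0)\le F(r_0)+\epsilon+F(r)$, which proves the claim.

(ii) *A family of trial pairs.* From now on $A$ is the optimizer from Proposition 1.2(ii). It is divergence free. Put $\rho=\rho_A$ and
$$a(R)=R\,e(R),\qquad n(R)=R\int_{|x|>R/2}|x|^{-1}\rho .$$
Summing Lemma 1.5 over the shells with $s=2^{j-1}R$, $j\ge0$, we get
$$n(R)\le C+Ca(R/4)^{3/4}.\tag{1.5}$$

Fix $\Lambda\ge2$ with $C_0\Lambda^{-2}\le\frac12$. Given $r,R>0$, put $\lambda=\Lambda R/r$ and take $b\in C_0^\infty(B_R,\mathbb R^3)$. Let $\chi\in C_0^\infty(B_R)$ be a cut-off equal to $1$ in $B_{R/2}$, with $|\nabla\chi|\le C/R$. Then
$$K_{A+b/\lambda}(\chi P_A\chi)\le2\int\bigl(|\nabla\chi|^2+\lambda^{-2}|b|^2\bigr)\rho .$$
Apply Lemma 1.4 to $A+b/\lambda$ with inner radius $R$, and change the gauge of the state accordingly. The new field $A'$ satisfies
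$$\|\partial A'\|^2\le\|\partial(A+b/\lambda)\|^2-e(\Lambda R)+C_0\Lambda^{-3}e(R).$$
After dilation by $\lambda$ the pair is supported in $B_r$. The terms $-\lambda\Phi(A)$ and $\lambda\kappa_c^{-1}\|\partial A\|^2$ cancel, and we are left with
$$F(r)\le C(r)\,n(R)+\frac{\frac12a(R)-a(\Lambda R)}{\kappa_cr}+Q(b)+\frac{r\|\partial b\|^2}{\kappa_c\Lambda R},\tag{1.6}$$
where
$$Q(b)=2\int|b|^2\rho+2\kappa_c^{-1}(\partial A,\partial b).$$

(iii) *The functions $a$ and $n$ are bounded.* Take $b=0$ and $r=r_0$. By (1.5) and (1.6),
$$a(\Lambda R)\le\tfrac12a(R)+C+Ca(R/4)^{3/4}\qquad\text{for all }R>0.$$
The finite quantity $a^*=\sup_{R\le T}a(R)$ therefore satisfies $a^*\le\frac12a^*+C+C(a^*)^{3/4}$, with $C$ independent of $T$. So $a$ is bounded, and so is $n$. In particular,
$$e(s)\le C/s,\qquad\int_{s<|x|<2s}\rho\le C\qquad\text{for all }s>0.\tag{1.7}$$

(iv) *We claim that $n(R)\to0$ as $R\to\infty$.* Let $R\to\infty$ in (1.6), with $r=r_0$ and $b$ fixed. We get $Q(b)\ge-C$ for all $b\in C_0^\infty$. Replacing $b$ by $tb$ and optimizing in $t$ gives $|(\partial A,\partial b)|^2\le C\int|b|^2\rho$. By the Riesz theorem,
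$$(\partial A,\partial b)=\int b\cdot v\,\rho\,dx\qquad\text{with }\int|v|^2\rho<\infty.$$

Consider the dilations $A^R$. By (1.7) and the Sobolev inequality in the exterior of a ball,
$$\|A^R\|_{L^6(|x|>s)}^2+\int_{|x|>s}|\partial A^R|^2\le C/s\qquad\text{for all }s,R>0.\tag{1.8}$$
For $b\in C_0^\infty(\mathbb R^3\setminus\{0\})$ we have, again by (1.7),
$$|(\partial A^R,\partial b)|=\Bigl|\int b(x/R)\cdot v\,\rho\Bigr|\le C(b)\Bigl(\int_{R\operatorname{supp}b}|v|^2\rho\Bigr)^{1/2}\to0 .$$
Hence every weak limit point $A^\infty$ of $A^R$ in $H^1_{\rm loc}(\mathbb R^3\setminus\{0\})$ is harmonic away from the origin. By (1.8) and the mean value property, $|A^\infty|\le C|x|^{-1}$. So $A^\infty=\mathbf c|x|^{-1}$ with a constant vector $\mathbf c$, and $\nabla\cdot A^\infty=0$ forces $\mathbf c=0$. (The same use of the gauge condition appears in [I1].)

Thus $A^R\to0$ in $L^2_{\rm loc}(\mathbb R^3\setminus\{0\})$. Since $\mathcal D_0$ has no kernel, Lemma 1.1 shows that the integral of $\rho_{A^R}$ over each fixed dyadic shell tends to zero. These integrals are uniformly bounded by (1.7). Therefore $n(R)=\int_{|x|>1/2}|x|^{-1}\rho_{A^R}\to0$.

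(v) Let $R\to\infty$ along a sequence for which $a(\Lambda R)$ tends to $\limsup_{s\to\infty}a(s)$. Along it the second term on the right of (1.6) has a non-positive upper limit. Hence $F(r)\le Q(b)$ for all $r$ and $b$.

By (i), $Q(b)\ge0$ for all $b$, so the linear part of $Q$ vanishes. This means that $\Delta A=0$, and so $A=0$. We have reached a contradiction. ∎

## 2. Local semiclassical trace estimates

### 2.1. Estimate from below

In this section $H=((hD-A)\cdot\boldsymbol\sigma)^2-V$, where $A\in H^1_{\rm loc}$ and $h$ is small. Put
$$\operatorname{Weyl}(V)=2(2\pi)^{-3}\int\min(p^2-V,0)\,dp=-\tfrac2{15\pi^2}V_+^{5/2}.$$
Let $\psi_0=c_0\exp(-(1-9|x|^2)^{-1})$ in $B_{1/3}$ and $\psi_0=0$ elsewhere, with $\|\psi_0\|=1$. We need only the cut-offs $\psi=\psi_0(x)(1+v\cdot x)^{1/2}$ with $|v|\le1$. We denote by $C^{5/2}$ the Hölder space. The following result is known.

**Theorem 2.1** ([I1], [EFS2]). *There is a universal $\varepsilon\in(0,1]$ such that for $\|V\|_{C^{5/2}(B_1)}\le c$ and all $A$*
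$$\operatorname{Tr}^-(\psi H\psi)\ge h^{-3}\int\psi^2\operatorname{Weyl}(V)-Ch^{-2+\varepsilon}-Ch^{-2}\int_{B_1}|\partial A|^2 .$$

This is the lower bound in [I1, Theorem 1.4.1(i)], where $\varepsilon=1$; the field energy is localized to $B_1$ by Lemma 1.4. When sufficiently many derivatives of $V$ are bounded it is [EFS2, Theorem 3.1]. The latter version suffices for all our results on $S(\kappa)$. It also suffices for molecules with $N\ge Z$, by the bounds on the Thomas–Fermi potential in [SS, Theorem 7].

### 2.2. Estimate from above

If $\int g_u^2\,du=1$ and $0\le\gamma_u\le1$, then $0\le\int g_u\gamma_ug_u\,du\le1$. Using such operators as trial states gives
$$\operatorname{Tr}^-(\psi H\psi)\le\int\operatorname{Tr}^-(g_u\psi H\psi g_u)\,du .\tag{2.1}$$
(One takes $\gamma_u$ from a countable family and exhausts the domain of integration.) We may also use trial operators which become states only after a smooth compactly supported cut-off.

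**Proposition 2.2.** *For a sufficiently small universal $\varepsilon>0$, for $\|V\|_{C^2(B_1)}\le c$ and for all $A$,*
$$\operatorname{Tr}^-(\psi H\psi)\le h^{-3}\int\psi^2\operatorname{Weyl}(V)+Ch^{-2+\varepsilon}+Ch^{-2}\int_{B_1}|\partial A|^2 .$$

We divide the Fermi sphere into patches, a device familiar from bosonization (see e.g. [BNPSS]). In each patch an eikonal phase moves the free Fermi surface to the correct position.

*Proof.* Rescale $x\mapsto x/h$. Then $h$ disappears from the operator, and $|\partial^jV|\le Ch^j$ for $j\le2$. Put
$$\tau=h^{1/2},\qquad J=h^{-\varepsilon/2},\qquad\ell=J/\tau,$$
and $\mathcal X(\zeta)=\operatorname{Tr}^-(\zeta H\zeta)-\int\zeta^2\operatorname{Weyl}(V)$. Use (2.1) with a partition on the scale $\ell$, and note that $h^{-3}\ell^{-2}=h^{-2+\varepsilon}$. After a translation it suffices to prove
$$\mathcal X(\zeta)\le C\ell+Ch^{-1}Y,\qquad Y=\int_{B_{4\ell}}|\partial A|^2,\tag{2.2}$$
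for $\zeta$ supported in $B_\ell$ with $|\zeta|+\ell|\nabla\zeta|\le C$. Let $k=V(0)_+^{1/2}$.

(i) *Two easy cases.* Let $\zeta'$ be supported in a ball $B'$ of radius $s$, with $|\zeta'|+s|\nabla\zeta'|\le C$. Let $k'^2$ be the value of $V_+$ at its centre, and let $\bar A$ be the mean of $A$ over $B'$. The trial operator $\mathbf 1(|D-\bar A|<k')$ has energy
$$2(2\pi)^{-3}\int\!\!\int_{|p|<k'}\bigl(\zeta'^2(p^2-V+|A-\bar A|^2)+|\nabla\zeta'|^2\bigr)\,dp\,dx .$$
By the Poincaré inequality,
$$\mathcal X(\zeta')\le Cs+Cs^3\bigl(k'+(hs)^{1/2}\bigr)(hs)^2+Ck'^3s^2\int_{B'}|\partial A|^2 .$$
If $k\le J^{-4}$, this gives (2.2) with $s=\ell$.

If $Y\ge h^2\ell^3$, we first subdivide by (2.1) on the scale $s=\tau^{-1}$. We get $\mathcal X(\zeta)\le Ch\ell^3+Ch^{-1}Y$, which again gives (2.2).

(ii) *The trial operator.* Assume now that $k\ge J^{-4}$ and $Y\le h^2\ell^3$. We write $O_J(t)$ for quantities bounded by $CJ^{n}t$ with a universal $n$. Since $\varepsilon$ is small, $\tau$ is smaller than every negative power of $J$ that occurs.

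We may assume that $A$ has mean zero in $B_{4\ell}$, so that $\int_{B_{4\ell}}|A|^2\le CJ^2\tau^2\ell^3$. Let $A'$ be a mollification of $A$ on the scale $\tau^{-1}$. Let $v(x)=x\cdot\nabla V(0)/2k$. In $B_{3\ell}$ we have
$$|\partial^jA'|+|\partial^jv|\le CJ^5\tau^{1+j},\qquad V^{1/2}=k+v+O_J(\tau^2),\qquad\int_{B_{3\ell}}|A-A'|^2\le Ch^{-1}Y.\tag{2.3}$$

Take $g\in C_0^\infty(B_2)$ equal to $1$ in $B_1$. For a unit vector $\omega$ put
$$\varphi_\omega(x)=g(x/\ell)\int_0^{\omega\cdot x}(\omega\cdot A'+v)(x-t\omega)\,dt .$$
Then
$$\omega\cdot\nabla\varphi_\omega=\omega\cdot A'+v\ \text{ in }B_\ell,\qquad|\partial^j\varphi_\omega|\le CJ^6\tau^j\ \text{ in }\mathbb R^3\quad(j\le3).\tag{2.4}$$

Let $\theta=J^{-11}$ and $\chi_\eta(p)=\theta^{-3/2}\psi_0((p-\eta)/\theta)$, so that $\int\chi_\eta^2\,d\eta=1$. With $\hat\eta=\eta/|\eta|$ define
$$\gamma=\int_{|\eta|<k+1}\chi_\eta(D)\,e^{i\varphi_{\hat\eta}}\,\mathbf 1(|D|<k)\,e^{-i\varphi_{\hat\eta}}\,\chi_\eta(D)\,d\eta .$$
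Clearly $0\le\gamma\le1$. Since $\gamma$ acts trivially on spin,
$$\operatorname{Tr}(H\zeta\gamma\zeta)=\frac2{(2\pi)^{3}}\int_{|\eta|<k+1}\int_{|\xi|<k}\int\bigl(|(D-A)\zeta u|^2-V|\zeta u|^2\bigr)\,dx\,d\xi\,d\eta,$$
where $u=\chi_\eta(D)e^{i\Theta}$, $\Theta=\xi\cdot x+\varphi$ and $\varphi=\varphi_{\hat\eta}$.

(iii) *Reduction to a phase space integral.* Write $\chi_\eta(p)=\int G(s)e^{-is\cdot p}\,ds$, and put $p=\nabla\Theta(x)$. Then $u=ae^{i\Theta}$ with
$$a(x)=\int G(s)e^{-is\cdot p}e^{ir(x,s)}\,ds,\qquad r=\varphi(x-s)-\varphi(x)+s\cdot\nabla\varphi(x).$$
By (2.4),
$$r=\tfrac12\sum_{j,l}s_js_l\,\partial_j\partial_l\varphi+O_J(\tau^3|s|^3),\qquad\nabla_xr=O_J(\tau^3|s|^2).$$
Each moment of $|G|$ is $O_J(1)$. Hence
$$a=\chi_\eta(p)-\tfrac i2\sum_{j,l}\partial_j\partial_l\varphi\,(\partial_j\partial_l\chi_\eta)(p)+O_J(\tau^3),\qquad\nabla a=\nabla_x\bigl(\chi_\eta(p)\bigr)+O_J(\tau^3).$$
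The correction of order $\tau^2$ in $a$ is imaginary, and the main term of $\nabla a$ is real. Therefore
$$|a|^2=\chi_\eta(p)^2+O_J(\tau^3),\qquad\operatorname{Im}(\bar a\nabla a)=O_J(\tau^3),\qquad\nabla a=O_J(\tau^2).$$

Insert these into the identity
$$|(D-A)\zeta u|^2=\zeta^2|p-A|^2|a|^2+2\zeta^2(p-A)\cdot\operatorname{Im}(\bar a\nabla a)+|\nabla(\zeta a)|^2,$$
and change variables from $\xi$ to $p$. We obtain
$$\operatorname{Tr}(H\zeta\gamma\zeta)\le\frac2{(2\pi)^{3}}\iint\zeta^2\bigl(|p-A|^2-V\bigr)f(x,p)\,dp\,dx+C\ell+O_J(\tau^3\ell^3),\tag{2.5}$$
where
$$f(x,p)=\int\chi_\eta(p)^2\,\mathbf 1\bigl(|p-\nabla\varphi_{\hat\eta}(x)|<k\bigr)\,d\eta\in[0,1].$$
The restriction $|\eta|<k+1$ holds automatically in this integral. For small $\varepsilon$ the last term of (2.5) is $O(\ell)$.

(iv) *Position of the Fermi surface.* Let $x\in B_\ell$. If $|p|\le k/2$, then $f=1$ and $|p-A'|<V^{1/2}$. If $|p|\ge k/2$ and $\chi_\eta(p)\ne0$, then $|\hat p-\hat\eta|\le CJ^{-7}$. In this case (2.3) and (2.4) give
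$$\bigl(|p-\nabla\varphi_{\hat\eta}|-k\bigr)-\bigl(|p-A'|-V^{1/2}\bigr)=(\hat p-\hat\eta)\cdot(A'-\nabla\varphi_{\hat\eta})+O_J(\tau^2)=O(\ell^{-1}).$$
So $f(x,\cdot)$ differs from $\mathbf 1(|p-A|^2<V)$ only where
$$\bigl||p-A|-V^{1/2}\bigr|\le C\ell^{-1}+|A-A'|.$$
Both functions are supported in sets of bounded measure. Hence the $p$-integral in (2.5) exceeds its Weyl value by at most $C\ell^{-2}+C|A-A'|^2$. Integrating in $x$ and using (2.3), we obtain (2.2). ∎

## 3. Global trace asymptotics with Coulomb singularities

### 3.1. Problem and localization

Let $d(x)=\min_m|x-y_m|$, and let $L$ be large. We call $W$ *$L$-admissible*, with charges $z_m\in(0,c]$, if $W_+\in L^{5/2}$ and the following two conditions hold.

(3.1) $\ |y_m-y_{m'}|\ge L$ for $m\ne m'$, and $\bigl|W-z_m|x-y_m|^{-1}\bigr|\le c/L$ in $B(y_m,L/2)$.

(3.2) For some $\mu\ge0$, all functions $x\mapsto d(u)\,(W+\mu)(u+d(u)x)$ with $d(u)>0$ have norm at most $c$ in $C^{5/2}(B_{1/2})$.

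Constants below may depend on $c$ and $M$. Let $\varepsilon$ serve in both Theorem 2.1 and Proposition 2.2, and put $\nu=\varepsilon/8$.

We use the multiscale method of [IS] with the continuous partition of [SS]. Put
$$\ell(u)=\tfrac18(1+d(u))^{1-\nu},\qquad\psi_u(x)=\psi_0(y)\bigl(1+y\cdot\nabla\ell(u)\bigr)^{1/2},\qquad y=\frac{x-u}{\ell(u)}.$$
For fixed $x$ and $|y|<1$, the equation $u=x-y\ell(u)$ has a unique solution. The map $u\mapsto y$ has Jacobian $\ell^{-3}(1+y\cdot\nabla\ell)$. Hence $\int\psi_u^2\,\ell(u)^{-3}du=1$.

Let $R_0\le R\le L^{1/2}$, where $R_0$ is a large constant. Define $\phi_m\ge0$ by
$$\phi_m^2=\int_{|u-y_m|<R}\psi_u^2\,\ell(u)^{-3}du .$$
Then $\phi_m=\phi_R(\cdot-y_m)$, where $\phi_R$ depends only on $R$. It equals $1$ in $B_{R/2}$ and is supported in $B_{2R}$. By the Cauchy–Schwarz inequality, $|\nabla\phi_m|\le C/\ell$. Put
$$\mathcal S_R(z,A)=\operatorname{Tr}^-\bigl(\phi_RH_{A,z/|x|}\phi_R\bigr)-\int\phi_R^2\operatorname{Weyl}(z/|x|).$$
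This depends only on the restriction of $A$ to $B_{2R}$, modulo constants.

Suppose that $|W_1|,|W_2|\le C/|x|$ and $|W_1-W_2|\le t/|x|$ in $B_{2R}$. Corollary 1.3, applied to trial states of non-positive energy, gives
$$\bigl|\operatorname{Tr}^-(\phi_RH_{A,W_1}\phi_R)-\operatorname{Tr}^-(\phi_RH_{A,W_2}\phi_R)\bigr|\le Ct\bigl(R^{1/2}+\|\partial A\|^2\bigr).\tag{3.3}$$
The corresponding Weyl terms differ by at most $CtR^{1/2}$.

**Proposition 3.1.** *Let $W$ be $L$-admissible and $R_0\le R\le L^{1/2}$. Then for all $A$*
$$\Bigl|\operatorname{Tr}^-H_{A,W}-\int\operatorname{Weyl}(W)-\sum_m\mathcal S_R\bigl(z_m,A(\cdot+y_m)\bigr)\Bigr|\le CR^{-\nu}\bigl(1+\|\partial A\|^2\bigr).$$
*If $A=0$ in $\{d>1\}$, the estimate from above holds with error $CR^{-\nu}+CRL^{-1}\|\partial A\|^2$.*

*Proof.* As in (2.1), $\operatorname{Tr}^-H_{A,W}$ is at most
$$\sum_m\operatorname{Tr}^-(\phi_mH_{A,W}\phi_m)+\int_{d(u)\ge R}\operatorname{Tr}^-(\psi_uH_{A,W}\psi_u)\,\ell(u)^{-3}du .$$
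By the IMS formula it is at least the same expression with $W$ replaced by $W+I$, where $0\le I\le C\ell^{-2}\mathbf 1(d\ge R/2)$.

Consider a point $u$ with $d=d(u)\ge R$, and write $\ell=\ell(u)$. For the lower bound replace $I$ by the constant $C\ell^{-2}$. If $\mu d$ exceeds a large constant, the potential is negative on $\operatorname{supp}\psi_u$, and both the trace and the Weyl term vanish.

Otherwise rescale $B(u,\ell)$ to $B_1$ and multiply the operator by $d$. We arrive at the setting of Section 2 with $h=d^{1/2}\ell^{-1}\asymp d^{\nu-1/2}$. In the original units, the local trace differs from its Weyl term by at most
$$Cd^{-1}h^{-2+\varepsilon}+C\frac\ell d\int_{B(u,\ell)}|\partial A|^2\le C\ell^3d^{-3-\nu}+Cd^{-\nu}\int_{B(u,\ell)}|\partial A|^2 .$$
The constant $C\ell^{-2}$ changes the Weyl term by at most $C\ell d^{-3/2}\le C\ell^3d^{-3-\nu}$. Integration in $u$ gives the total error $CR^{-\nu}\bigl(1+\int_{d>R/2}|\partial A|^2\bigr)$.

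In the terms with $\phi_m$ we use (3.3). We remove $I$ with $t=CR^{2\nu-1}$, and replace $W$ by $z_m|x-y_m|^{-1}$ with $t=CR/L$. In both cases $tR^{1/2}\le CR^{-\nu}$. The estimate from above needs only the second replacement, which proves the last claim. ∎

### 3.2. Single singularity

The potential $z|x|^{-1}-\mu$ is $\mu^{-1}$-admissible. By Proposition 3.1 the limit
$$\mathcal S(z,A)=\lim_{\mu\to+0}\Bigl(\operatorname{Tr}^-H_{A,\,z/|x|-\mu}-\int\operatorname{Weyl}(z/|x|-\mu)\Bigr)\tag{3.4}$$
exists, and
$$|\mathcal S(z,A)-\mathcal S_R(z,A)|\le CR^{-\nu}\bigl(1+\|\partial A\|^2\bigr).\tag{3.5}$$
Write $\mathcal S(A)=\mathcal S(1,A)$. By dilation, $\mathcal S(z,A^z)=z^2\mathcal S(A)$. Summing the hydrogen eigenvalues $-1/(4n^2)$ with multiplicities $2n^2$ gives $\mathcal S(0)=\frac14$.

**Proposition 3.2.** *(i) If $\kappa<\kappa_c$, then $\mathcal S(A)\ge-C(\kappa)-\kappa^{-1}\|\partial A\|^2$.*

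*(ii) $\mathcal S$ is weakly sequentially continuous on $\dot H^1$.*

*Proof.* (i) Take $\kappa'\in(\kappa,\kappa_c)$. Fix $R$ so large that $CR^{-\nu}\le\kappa^{-1}-\kappa'^{-1}$ in (3.5). Then apply Proposition 1.2(i) with $\kappa'$ and $r=2R$.

(ii) By (3.5) it suffices to consider $\mathcal S_R$. For $A$ in a bounded set, Corollary 1.3 restricts the infimum to states supported in $B_{2R}$ with $\operatorname{Tr}(1+D^2)\gamma\le C(R)$. For these states
$$|K_A(\gamma)^{1/2}-K_{A'}(\gamma)^{1/2}|\le C(R)\|A-A'\|_{L^3(B_{2R})}.$$
It remains to use Rellich's theorem. ∎

We define the Scott coefficient by
$$2S(\kappa)=\inf_A\bigl(\mathcal S(A)+\kappa^{-1}\|\partial A\|^2\bigr).\tag{3.6}$$
The convergence in (3.4) has rate $\mu^{\nu/2}(1+\|\partial A\|^2)$. By Proposition 3.2(i), the infimum therefore commutes with the limit when $\kappa<\kappa_c$. So $S$ extends the function of [EFS3, Lemma 2.5] and [I1]. By dilation,
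$$\inf_A\bigl(\mathcal S(z,A)+\kappa^{-1}\|\partial A\|^2\bigr)=2z^2S(z\kappa).\tag{3.7}$$

**Theorem 3.3.** *(i) For $\kappa<\kappa_c$ the infimum (3.6) is finite and attained. On $(0,\kappa_c)$ the function $S$ is continuous and non-increasing, it is concave in $\kappa^{-1}$, and $S(+0)=\frac18$.*

*(ii) $S(\kappa)=-\infty$ for $\kappa\ge\kappa_c$, and $S(\kappa)\to-\infty$ as $\kappa\uparrow\kappa_c$.*

*(iii) The number $\kappa_s=\inf\{\kappa:S(\kappa)<\frac18\}$ is smaller than $\kappa_c$. On $(\kappa_s,\kappa_c)$ the function $S$ is strictly decreasing, and every minimizer has $\nabla\times A\ne0$.*

*(iv) Let $A_n$ be minimizers for $\kappa_n\uparrow\kappa_c$. Then $\lambda_n=\|\partial A_n\|^2\to\infty$, and a subsequence of $A_n^{1/\lambda_n}$ converges in $\dot H^1$ to an optimizer of (1.4).*

*Proof.* (i) Minimizing sequences are bounded, by Proposition 3.2(i) with a slightly larger $\kappa$. So a minimizer exists by Proposition 3.2(ii). Comparison with $A=0$ shows that minimizers satisfy
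$$\|\partial A\|^2\le C(\bar\kappa)\,\kappa\qquad\text{for }\kappa\le\bar\kappa<\kappa_c.\tag{3.8}$$
Together with the continuity of $\mathcal S$ this gives $S(+0)=\frac18$. The remaining claims hold because $2S$ is a finite infimum of non-decreasing affine functions of $\kappa^{-1}$.

(ii) Let $A$ and $\gamma$ be supported in $B_1$. Use the last claim of Proposition 3.1 with $R=R_0$ and $L=\mu^{-1}\to\infty$. Since $\phi_{R_0}\gamma\phi_{R_0}=\gamma$, we get
$$\mathcal S(A)\le\mathcal S_{R_0}(1,A)+C\le K_A(\gamma)-\int|x|^{-1}\rho_\gamma+C',$$
where $C'$ is independent of $A$ and $\gamma$. By Theorem 1.6, $S(\kappa_c)=-\infty$. Being an infimum of continuous functions, $S$ is upper semicontinuous. This gives the limit as $\kappa\uparrow\kappa_c$.

(iii) By (ii), $\kappa_s<\kappa_c$. If a concave non-decreasing function of $\kappa^{-1}$ takes a value twice, that value is its limit at infinity, here $\frac18$. This proves strict monotonicity. A minimizer is divergence free, and it is non-zero when $S(\kappa)<\frac18$.

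(iv) By (ii) and Proposition 3.2(i), $\lambda_n\to\infty$, and $\mathcal S(A_n)\le-\lambda_n/\kappa_c$ for large $n$. Fix a large $R$. By (3.5), for large $n$ there are states $\gamma_n$ supported in $B_{2R}$ with
$$K_{A_n}(\gamma_n)-\int|x|^{-1}\rho_n\le-(\kappa_c^{-1}-CR^{-\nu})\lambda_n.$$
By Corollary 1.3, $K_{A_n}(\gamma_n)$ and $\operatorname{Tr}\gamma_n$ are $O(\lambda_n)$. Dilate by $\lambda_n^{-1}$ and apply (1.2) and Lemma 1.1. Any weak limit point $A$ of $A_n^{1/\lambda_n}$ has $\Phi(A)\ge\kappa_c^{-1}-CR^{-\nu}$. Since $R$ is arbitrary and $\|\partial A\|\le1$, it is an optimizer with $\|\partial A\|=1$. Hence the convergence is strong. ∎

### 3.3. Several singularities

From now on $\kappa\le c$ and $z_m\kappa\le\bar\kappa<\kappa_c$, and constants may depend on $\bar\kappa$. Test (3.6) at the coupling $\kappa'$ with a minimizer for $\kappa'/(1-t)$. By (3.8),
$$S\bigl(\kappa'/(1-t)\bigr)\ge S(\kappa')-Ct\qquad\text{for }\kappa'\le\bar\kappa\text{ and small }t\ge0.\tag{3.9}$$

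**Lemma 3.4.** *For large $R$ there are fields $A_m$ supported in $B_{R/2}$, with $\|\partial A_m\|\le C$, such that*
$$\mathcal S(z_m,A_m)+\kappa^{-1}\|\partial A_m\|^2\le2z_m^2S(z_m\kappa)+CR^{-\nu/2}.$$

*Proof.* By (3.8), a minimizer in (3.7) has $\kappa^{-1}\|\partial A\|^2\le C$. Apply Lemma 1.4 with $r=R^{1/2}$ and $\Lambda=r/2$. This leaves $\mathcal S_{r/2}$ unchanged and increases the field energy by $O(r^{-3})$. Now use (3.5). ∎

**Theorem 3.5.** *For an $L$-admissible potential $W$,*
$$\inf_A\bigl(\operatorname{Tr}^-H_{A,W}+\kappa^{-1}\|\partial A\|^2\bigr)=\int\operatorname{Weyl}(W)+\sum_m2z_m^2S(z_m\kappa)+O(L^{-\nu/2}).$$

*Proof.* We use Proposition 3.1 and (3.5) with $R=L^{1/2}$. For the estimate from above take $A=\sum A_m(\cdot-y_m)$, where $A_m$ is given by Lemma 3.4 with support in $B_{L/4}$.

For the estimate from below let $A$ be arbitrary. Apply Lemma 1.4 to $A(\cdot+y_m)$ with $r=2R$ and $\Lambda=R/4$. The balls $B(y_m,L/2)$ are disjoint, so the resulting fields satisfy $\sum\|\partial A_m\|^2\le(1+CR^{-3})\|\partial A\|^2$. Therefore
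$$\operatorname{Tr}^-H_{A,W}-\int\operatorname{Weyl}(W)+\kappa^{-1}\|\partial A\|^2\ge\sum_m\Bigl(\mathcal S(z_m,A_m)+\frac{1-CR^{-\nu}}{\kappa}\|\partial A_m\|^2\Bigr)-CR^{-\nu}.$$
It remains to use (3.7) and (3.9). ∎

## 4. Asymptotics of the ground state energy

### 4.1. Problem

We assume that
$$c^{-1}Z\le N\le cZ,\qquad Z_m\ge c^{-1}Z,\qquad|y_m-y_{m'}|\ge c^{-1}Z^{-1/3}\quad(m\ne m'),\tag{4.1}$$
and, until Subsection 4.4, that
$$\max_m\alpha Z_m\le\bar\kappa<\kappa_c.\tag{4.2}$$
Let $\mathsf D(\rho)=\iint|x-y|^{-1}\rho(x)\rho(y)\,dx\,dy$. We use three known results.

(a) The Lieb–Oxford inequality [LO]: the electron repulsion in a normalized wave function $\Psi$ is at least $\frac12\mathsf D(\rho_\Psi)-C\int\rho_\Psi^{4/3}$.

(b) Lieb's variational principle [L]: for every state with $\operatorname{Tr}\gamma\le N$,
$$\inf\operatorname{Spec}\mathsf H_A\le\operatorname{Tr}(H_{A,V}\gamma)+\tfrac12\mathsf D(\rho_\gamma).$$

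(c) The non-magnetic Scott correction: under (4.1),
$$E_N(0)\le\mathcal E_N^{\rm TF}+\tfrac14\sum_mZ_m^2+CZ^{2-1/30}.$$
For molecules this goes back to [IS]. See [SS, Theorem 1] for $N=Z$, and [I2, Section 4] for $N\asymp Z$ and a better remainder.

Rescale $x\mapsto Zx$ and divide energies by $Z^2$, keeping the same notation. The charges become $z_m=Z_m/Z$, and the repulsion acquires the factor $Z^{-1}$. The field energy becomes $\kappa^{-1}\|\partial A\|^2$ with $\kappa=\alpha Z\le M\kappa_c$. Write $e^{\rm TF}=Z^{-2}\mathcal E_N^{\rm TF}$.

Thomas–Fermi theory [LS] provides a density $\rho^{\rm TF}$ of mass $\min(N,Z)$ and a number $\mu\ge0$, which vanishes for $N\ge Z$. With $W=V-Z^{-1}|x|^{-1}*\rho^{\rm TF}-\mu$, they satisfy
$$\rho^{\rm TF}=\frac{W_+^{3/2}}{3\pi^2},\qquad0\le W+\mu\le V\le\frac1d,\qquad e^{\rm TF}=\int\operatorname{Weyl}(W)-\mu N-\frac{\mathsf D(\rho^{\rm TF})}{2Z}.$$

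We check that $W$ is $L$-admissible with $L\asymp Z^{2/3}$. From $\rho^{\rm TF}\le C(d^{-1}-\mu)_+^{3/2}$ and $\int\rho^{\rm TF}\asymp Z$ we get $\mu\le CZ^{-2/3}$ and $|x|^{-1}*\rho^{\rm TF}\le CZ^{1/3}$. This gives (3.1). It also shows that $e^{\rm TF}$ and $\int\operatorname{Weyl}(W)$ are $O(Z^{1/3})$.

Away from the nuclei $\Delta W=\frac4{3\pi}Z^{-1}W_+^{3/2}$, and the maximum principle gives the Sommerfeld bound $W\le CZ^2d^{-4}$. Consequently the functions $w$ in (3.2) satisfy $|w|+|\Delta w|\le C$ and $|\nabla\Delta w|\le C|\nabla w|$ in $B_{3/4}$. Interior elliptic estimates give (3.2).

Finally, put $\mathcal R(A,\gamma)=\operatorname{Tr}(H_{A,V}\gamma)+\frac1{2Z}\mathsf D(\rho_\gamma)$. If $\operatorname{Tr}\gamma=N$, then
$$\mathcal R(A,\gamma)=e^{\rm TF}+\operatorname{Tr}(H_{A,W}\gamma)-\int\operatorname{Weyl}(W)+\frac1{2Z}\mathsf D(\rho_\gamma-\rho^{\rm TF}).\tag{4.3}$$

### 4.2. Lower estimate

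Let $(A,\Psi)$ have rescaled total energy $\mathcal E\le0$. Let $\gamma$ be the one-particle density matrix of $\Psi$, and put $X=K_A(\gamma)+\kappa^{-1}\|\partial A\|^2$. By (a) and (1.2),
$$\mathcal E\ge\mathcal R(A,\gamma)+\kappa^{-1}\|\partial A\|^2-CX/Z-C(X/Z)^{1/2}.\tag{4.4}$$

Fix $t>0$ with $(1+t)\bar\kappa<\kappa_c$. Theorem 3.5 for the potential $(1+t)W$ gives $X-(1+t)\int W\rho_\gamma\ge-CZ^{1/3}$. Hence
$$X-\int W\rho_\gamma\ge\frac t{1+t}X-CZ^{1/3}.$$
Together with (4.3), (4.4) and $\mathcal E\le0$ this implies
$$X\le CZ^{1/3},\qquad\mathcal E\ge\mathcal R(A,\gamma)+\kappa^{-1}\|\partial A\|^2-CZ^{-1/3}.\tag{4.5}$$
Now (4.3) and Theorem 3.5 give
$$\mathcal E\ge e^{\rm TF}+\sum_m2z_m^2S(z_m\kappa)+\frac1{2Z}\mathsf D(\rho_\Psi-\rho^{\rm TF})-CZ^{-\nu/3}.\tag{4.6}$$

### 4.3. Upper estimate

We take a non-magnetic state and replace its cores by magnetic ones. Let $\gamma_0$ be the one-particle density matrix of an approximate ground state for $A=0$, and let $\rho_0$ be its density. By (c) and (4.5),
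$$\operatorname{Tr}\gamma_0=N,\qquad\operatorname{Tr}D^2\gamma_0\le CZ^{1/3},\qquad\mathcal R(0,\gamma_0)\le e^{\rm TF}+\tfrac14\sum z_m^2+CZ^{-1/30}.\tag{4.7}$$
Let $R=Z^{1/6}$.

(i) *Number of electrons in the cores.* Let $U=R^{-1}\sum_mg((x-y_m)/R)$, where $0\le g\in C_0^\infty(B_3)$ and $g=1$ in $B_2$. The potential $W+U$ is $R$-admissible. By Proposition 3.1 and (3.5),
$$\operatorname{Tr}(H_{0,W+U}\gamma_0)\ge\int\operatorname{Weyl}(W+U)-C\ge\int\operatorname{Weyl}(W)-CR^{1/2}.$$
On the other hand, $\operatorname{Tr}(H_{0,W}\gamma_0)\le\int\operatorname{Weyl}(W)+C$ by (4.3) and (4.7). Subtracting, we obtain
$$\int_{d<2R}\rho_0\le CR^{3/2}.\tag{4.8}$$

(ii) *Replacement of the cores.* Take $A_m$ from Lemma 3.4, and put $A=\sum A_m(\cdot-y_m)$. Let $\chi=(1-\sum\phi_m^2)^{1/2}$. Like $\phi_m$, it satisfies $|\nabla\chi|\le C/\ell$, and it vanishes on the support of $A$.

Choose states $\gamma_m$ of non-positive energy that realize $\operatorname{Tr}^-(\phi_mH_{A,V}\phi_m)$ up to $Z^{-1}$. Then
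$$\gamma=\chi\gamma_0\chi+\gamma',\qquad\gamma'=\sum_m\phi_m\gamma_m\phi_m,$$
is a state. By (4.8), the IMS error for $\gamma_0$ and the partition $(\chi,\phi_1,\dots,\phi_M)$ is at most $CR^{2\nu-1/2}$. Therefore
$$\operatorname{Tr}(H_{A,V}\gamma)\le\operatorname{Tr}(H_{0,V}\gamma_0)+\sum_m\Bigl(\operatorname{Tr}^-(\phi_mH_{A,V}\phi_m)-\operatorname{Tr}^-(\phi_mH_{0,V}\phi_m)\Bigr)+CR^{-\nu}.$$
By (3.3) and (3.5), the $m$-th difference equals $\mathcal S(z_m,A_m)-\frac14z_m^2+O(R^{-\nu})$.

(iii) *Repulsion and normalization.* By Corollary 1.3, $\operatorname{Tr}(1+D^2)\gamma'\le CR^{3/2}$. Hardy's inequality and (4.7) give $|x|^{-1}*(\rho_0+\rho_{\gamma'})\le CZ^{2/3}$. Since $\rho_\gamma\le\rho_0+\rho_{\gamma'}$,
$$Z^{-1}\bigl(\mathsf D(\rho_\gamma)-\mathsf D(\rho_0)\bigr)\le CZ^{-1/3}R^{3/2}=CZ^{-1/12}.$$
Combining this with (ii), (4.7) and Lemma 3.4, we get
$$\mathcal R(A,\gamma)+\kappa^{-1}\|\partial A\|^2\le e^{\rm TF}+\sum_m2z_m^2S(z_m\kappa)+CZ^{-\nu/12}.\tag{4.9}$$

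Finally, replace $\gamma$ by $t\gamma$, where $t=\min(1,N/\operatorname{Tr}\gamma)\ge1-CR^{3/2}/Z$. Since $\mathcal R(A,t\gamma)\le t\mathcal R(A,\gamma)$, this adds at most $CR^{3/2}Z^{-2/3}$ to the right-hand side of (4.9). By (b), the same bound holds for $Z^{-2}E_N^*$.

### 4.4. Main theorems

We return to the original units. Estimates (4.6) and (4.9) prove the following theorem, with $\delta=\nu/12$.

**Theorem 4.1.** *There is a universal $\delta>0$ such that under (4.1) and (4.2), as $Z\to\infty$,*
$$E_N^*=\mathcal E_N^{\rm TF}+\sum_{1\le m\le M}2Z_m^2S(\alpha Z_m)+O(Z^{2-\delta}).$$
*If the energy of $(A,\Psi)$ is at most $E_N^*+Z^{2-\delta}$, then $\mathsf D(\rho_\Psi-\rho^{\rm TF})=O(Z^{2-\delta})$. The constants depend only on $M$, $c$ and $\bar\kappa$.*

The range (4.2) cannot be enlarged.

**Theorem 4.2.** *Assume (4.1).*

*(i) If $\max_m\alpha Z_m\ge\kappa$ for a fixed $\kappa>\kappa_c$, then $E_N^*=-\infty$ for large $Z$.*

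*(ii) If $Z\to\infty$ and $\max_m\alpha Z_m\to\kappa_c$, then $Z^{-2}(E_N^*-\mathcal E_N^{\rm TF})\to-\infty$.*

*Proof.* (i) Choose $A$ and a projector $\gamma\le P_A$ of finite rank such that
$$\epsilon=\int|x|^{-1}\rho_\gamma-\kappa^{-1}\|\partial A\|^2>0.$$
Dilate this pair by $\lambda$ and centre it at a nucleus with $\alpha Z_m\ge\kappa$. For large $Z$, (b) gives $E_N^*\le\lambda\bigl(-\epsilon Z_m+\frac12\mathsf D(\rho_\gamma)\bigr)$, and the bracket is negative. Let $\lambda\to\infty$.

(ii) Decreasing $\alpha$ can only increase $E_N^*$. Fix $\kappa<\kappa_c$ with $S(\kappa)<0$, and decrease $\alpha$ until $\max_m\alpha Z_m=\kappa$. By Theorem 4.1, the upper limit in question is at most $2M^{-2}S(\kappa)+\frac14$. Now use Theorem 3.3(ii). ∎

**Theorem 4.3.** *Assume (4.1). Let $Z\to\infty$ along a sequence for which $\alpha Z_m\to\kappa_m\in(0,\kappa_c)$, and let $E_N(A)=E_N^*+o(Z^2)$. Then there are minimizers $A_m$ of (3.6) with $\kappa=\kappa_m$ such that, along a subsequence,*
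$$\alpha^{-1}\int\Bigl|\nabla\times A-\sum_mZ_m^2(\nabla\times A_m)\bigl(Z_m(x-y_m)\bigr)\Bigr|^2dx=o(Z^2).$$
*If $\kappa_m>\kappa_s$ for some $m$, then*
$$E_N(0)-E_N^*\asymp Z^2\qquad\text{and}\qquad\alpha^{-1}\int|\nabla\times A|^2\,dx\asymp Z^2 .$$

*Proof.* Take $A$ divergence free and use the rescaled units. By (4.3), (4.5) and Theorem 4.1,
$$\operatorname{Tr}^-H_{A,W}-\int\operatorname{Weyl}(W)+\kappa^{-1}\|\partial A\|^2\le\sum_m2z_m^2S(z_m\kappa)+o(1).\tag{4.10}$$
Theorem 3.5 with a slightly larger $\kappa$ then gives $\|\partial A\|\le C$.

Pass to a subsequence along which $z_m$ and $\kappa$ converge, and $A(\cdot+y_m)$ converges weakly to some $A_{(m)}$. Put $A'=A-\sum A_{(m)}(\cdot-y_m)$. The distances between the nuclei tend to infinity, so
$$\|\partial A\|^2=\sum_m\|\partial A_{(m)}\|^2+\|\partial A'\|^2+o(1).$$
By Proposition 3.1, (3.5) and Proposition 3.2(ii), the left-hand side of (4.10) equals
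$$\sum_m\bigl(\mathcal S(z_m,A_{(m)})+\kappa^{-1}\|\partial A_{(m)}\|^2\bigr)+\kappa^{-1}\|\partial A'\|^2+o(1).$$
Comparison with (3.7) shows that $\|\partial A'\|\to0$, and that each $A_{(m)}$ is a minimizer in (3.7) for the limiting parameters. This is the first claim.

The size of the field energy now follows from Theorem 3.3(iii). For the energy gain, apply Theorem 4.1 and use $E_N(0)=\mathcal E_N^{\rm TF}+\frac14\sum Z_m^2+o(Z^2)$. ∎

### 4.5. Problems and remarks

**Remark 4.4.** The functional in (3.6) is invariant under rotations and under time reversal $A\mapsto-A$. A non-zero divergence-free field in $L^2$ cannot be invariant under all rotations. Hence for $\kappa_s<\kappa<\kappa_c$ every minimizer breaks both symmetries. In particular, the minimizer is not unique.

**Problem 4.5.** (i) Find the rate of divergence in (0.3). Our proof is by contradiction and gives none.

(ii) Determine whether the term of order $Z^{5/3}$ in the magnetized phase is still the Dirac–Schwinger term.
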